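\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\MinVol}{MinVol}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Volume Collapse without Polarization in Dimension Six, and the Values of the Minimal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^n$ be a closed manifold and let $\MinVol(M)$ be the infimum of the volumes of its metrics with $|sec|\leq1$. Cheeger and Gromov showed that $\MinVol(M)=0$ if $M$ has a polarized $F$-structure, and Rong proved the converse for $n=4$. We show that the converse fails for $n=6$ and for all $n\geq8$: there is an $M$ with $\MinVol(M)=0$ such that no manifold homotopy equivalent to a finite cover of $M$ has a polarized $F$-structure. The obstruction is a higher signature, and the collapse comes from the mixing of a toral automorphism. We also prove a sharp connected sum inequality for manifolds of large diameter, and use it to show that for $n\geq10$ the minimal volumes of closed $n$-manifolds are dense in $[0,\infty)$.
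\end{abstract}

\section{Introduction}

A manifold which collapses with bounded sectional curvature acquires local symmetries. This is the content of the theory developed in \cite{CG1}, \cite{CG2}, \cite{F}, \cite{CFG}, and Naber and Tian \cite{NT} have shown how the isotropy of these symmetries governs the singularities of the limit space. We are concerned here with the global role of the isotropy, as measured by Gromov's minimal volume \cite{G}
\[
\MinVol(M)=\inf\{\Vol(M,g): |sec_g|\leq 1\}.
\]
If the local torus actions can be polarized, which means that one can choose directions in them which avoid the isotropy, then $\MinVol(M)=0$ by \cite{CG1}. The basic question is whether all volume collapse arises in this way.

Sufficiently small volume does force a polarized $F$-structure in dimension three, in dimension four by Rong \cite{R1}, and under a diameter bound by Cheeger and Rong \cite{CR}. The same statement in general would imply Gromov's gap conjecture, that $\MinVol(M^n)<\epsilon(n)$ forces $\MinVol(M^n)=0$, and it has been the standard route to that conjecture, see \cite{R3}. On the other hand Song \cite{So}, referring to \cite[Remark 4.1]{CG1}, records the expectation that volume collapse does not always yield a polarization. We will see that this route is closed already in dimension six.

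\begin{definition}\label{def_F}
An \emph{$F$-structure} on a closed manifold $M$ consists of a finite cover by connected open sets $U_a$ and, for each $a$, an effective action of a torus $T_a$ on a finite normal cover of $U_a$, normalized by the deck group. Each $U_a\cap U_b$ must be a union of orbits of both actions, and the local vector fields generating the two actions must commute there. A \emph{polarization} is a choice of nonzero deck invariant subspaces $\h_a\subseteq\Lie(T_a)$ such that, whenever $z\in U_{a_1}\cap\dots\cap U_{a_r}$, a linear combination of local fields from $\h_{a_1},\dots,\h_{a_r}$ which vanishes at $z$ vanishes near $z$.
\end{definition}

This includes the polarizations of \cite{CG1}, whose orbits need not be closed, as well as the narrower usage in which $\h_a=\Lie(T_a)$. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $n=6$ or $n\geq8$. There is a closed connected oriented $n$-manifold $M$ with $\MinVol(M)=0$ such that no closed manifold homotopy equivalent to a finite cover of $M$ admits a polarized $F$-structure.
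\end{theorem}

\begin{remark}
By \cite{CR} every volume collapsing sequence of metrics on $M$ with $|sec|\le1$ has diameter tending to infinity. In particular the diameter bound in the theorem of Cheeger and Rong cannot be dropped, even on a fixed six-manifold.
\end{remark}

To state the obstruction, fix a free subgroup $\Gamma\leq SL_2(\Z)$ of rank two in which every nontrivial element has trace of absolute value greater than $2$. High powers of two hyperbolic matrices with no common eigenline generate such a group. Let $G=\Z^2\rtimes\Gamma$. The two dimensional space $H^1(\Gamma;(\R^2)^*)$ is a subspace of $H^2(G;\R)$.

\begin{theorem}\label{thm_obs}
Let $H$ be a point or a closed oriented hyperbolic manifold of dimension at least two, with volume class $\omega_H$. Let $M$ be a closed oriented manifold of dimension $6+\dim H$ with a polarized $F$-structure. Then for all maps $f:M\to BG$ and $h:M\to H$ and all $x\in H^1(\Gamma;(\R^2)^*)$ we have
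\[
\langle p_1(M)\cup f^*x\cup h^*\omega_H,[M]\rangle=0 .
\]
\end{theorem}

The torus bundles which we use for Theorem \ref{thm_main} also give information on the values of the minimal volume.

\begin{theorem}\label{thm_dense}
For each $n\geq10$ the minimal volumes of closed connected oriented $n$-manifolds form a dense subset of $[0,\infty)$.
\end{theorem}

In particular there is no gap at zero in these dimensions. The analogous statement for the simplicial volume is due to Heuer and L\"oh \cite{HL}, who could use its additivity under connected sums. Our substitute for additivity is the next result. The coefficient one in front of the volumes is essential to us; compare the inequality with a dimensional constant in \cite{So}.

\begin{theorem}\label{thm_sum}
Let $n\geq4$ and $V,\delta>0$. There is a $D=D(n,V,\delta)$ such that if $(M_1,g_1)$ and $(M_2,g_2)$ are closed connected oriented $n$-manifolds with $|sec|\leq1$, volume at most $V$ and diameter at least $D$, then for some $S^{n-2}$-bundle $S$ over $S^2$
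\[
\MinVol(M_1\#M_2\#S)\leq \Vol(g_1)+\Vol(g_2)+\delta .
\]
\end{theorem}

Our methods do not decide the polarization question for $n=5,7$, nor the gap conjecture for $5\leq n\leq 9$.

The paper is organized as follows. Section \ref{sec_pol} proves Theorem \ref{thm_obs}. In Section \ref{sec_tb} we study a stratum of circle isotropy which is a $T^2$-bundle over a surface. The normal holonomy of its fibers sweeps out an area in the dual torus, and we bound the minimal volume by this area. In Section \ref{sec_tb2} we add handles to the stratum, inside a fixed manifold, so that almost all of the area cancels. Sections \ref{sec_main} and \ref{sec_dense} prove Theorems \ref{thm_main} and \ref{thm_dense}, and Appendix \ref{sec_sum} proves Theorem \ref{thm_sum}.

We will need the following four dimensional example, which is of the type found by Januszkiewicz \cite[Example 1.9]{CG1}.

\begin{example}\label{ex_F}
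Remove neighborhoods of the twelve nodal fibers from a generic rational elliptic surface. The result $F^\circ$ is a $T^2$-bundle over a planar surface, and it has signature $-8$. Each boundary component is a circle bundle over $T^2$ whose fiber is the vanishing cycle. Fill these in with twelve copies of the corresponding disc bundle, which has Euler number $e=\pm1$. We obtain a closed manifold $F$ with $\sigma(F)=-8+12e\neq0$.
\end{example}

\section{Structure of Polarized Manifolds}\label{sec_pol}

In this section we prove Theorem \ref{thm_obs} by choosing differential forms whose product vanishes at every point.

After shrinking the $U_a$ we fix, as in \cite[\S1]{CG1}, a metric and functions $\phi_a:M\to[0,1]$ supported in $U_a$, all invariant under every local action, such that the interiors $V_a$ of the sets $\{\phi_a=1\}$ cover $M$. A set is \emph{saturated} if it is a union of orbits of each local action. Let $\mathcal D_z\subseteq T_zM$ be the nonzero subspace spanned by the $\h_a$ with $z\in V_a$. We call a form \emph{horizontal} if it is annihilated by $\mathcal D_z$ at each $z$. The first lemma is the usual basic connection argument.

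\begin{lemma}\label{lem_p1}
The class $p_1(M)$ is represented by a horizontal form.
\end{lemma}
\begin{proof}
For a nonempty set $I$ of indices, the $\h_a$ with $a\in I$ span a local system $\h_I$ of commuting Killing fields on $\bigcap_{a\in I}U_a$, and it acts locally freely. For a tangent vector $w$ let $\hat w\in\h_I$ be the field whose value is the orthogonal projection of $w$ to the orbit. Define $\nabla^I_wY=\nabla_wY-\nabla_Y\hat w$. This connection is invariant under all local actions, and $\nabla^I_v=\mathcal L_v$ for $v\in\h_I$. Now set
\[
\nabla'=\sum_I\Big(\prod_{a\in I}\phi_a\prod_{a\notin I}(1-\phi_a)\Big)\nabla^I .
\]
On $V_a$ only the sets $I$ containing $a$ contribute. So for $v\in\h_a$ the connection $\nabla'$ is $v$-invariant and $\nabla'_v=\mathcal L_v$. Hence $v$ annihilates its curvature on $V_a$.
\end{proof}

Let $\Delta$ be either $\Gamma$ or $\pi_1(H)$. Each nontrivial element of $\Delta$ lies in a unique maximal cyclic subgroup. This subgroup is its own normalizer and contains the centralizer of the element. Given $\rho:\pi_1(M)\to\Delta$, call the index $a$ \emph{tame} if $\rho$ kills the loops traced out by the circle subgroups of $T_a$, and \emph{wild} otherwise. Let $K_\rho$ be the union of the supports of the wild $\phi_a$. It is compact and saturated.

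\begin{lemma}\label{lem_wild}
The image of $\rho$ is cyclic on each component of the union of the wild $U_a$.
\end{lemma}
\begin{proof}
Each component of the preimage of a wild $U_a$ in the universal cover of $M$ determines a nontrivial abelian subgroup of $\Delta$, and hence a maximal cyclic subgroup. Two such components which meet determine the same one, because the actions commute. The stabilizer of a component of the union therefore maps into the normalizer of a maximal cyclic subgroup.
\end{proof}

\begin{lemma}\label{lem_hyp}
The class $h^*\omega_H$ is represented by a horizontal form.
\end{lemma}
\begin{proof}
We may assume $\dim H\geq2$. Take $\rho=h_*$. By Lemma \ref{lem_wild} we can homotope $h$ so that a neighborhood of $K_\rho$ maps into closed geodesics. For a tame index $a$ the restriction of $h$ to a $T_a$-orbit lifts to hyperbolic space, where it has a center of mass. Move $h(z)$ toward this center of mass through the fraction $\phi_a(z)$ of the distance. The new map is constant on the $T_a$-orbits in $V_a$.

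Do this for each tame index in turn. Since the actions commute and preserve the $\phi_a$, the earlier invariance properties are retained. Since geodesics are convex and $K_\rho$ is saturated, the map still has rank at most one near $K_\rho$. The pullback of the volume form thus vanishes on $K_\rho$ and is horizontal elsewhere.
\end{proof}

\begin{lemma}\label{lem_avg}
Let $\omega$ be a closed $1$-form with values in a flat bundle whose holonomy factors through $\rho$. Then $\omega$ is cohomologous to a form $\omega'$ such that $\omega'(v)$ is parallel on $V_a$ for all tame $a$ and $v\in\Lie(T_a)$. If $v$ generates a circle of period one then $\omega'(v)$ is the period of $\omega$ over the orbit. If $\omega$ vanishes near a compact saturated set then so does $\omega'$.
\end{lemma}
\begin{proof}
For tame $a$ the torus $T_a$ acts on the flat bundle by parallel transport. Let $A_a$ denote averaging over $T_a$. There is a unique section $k_a$ with $A_a\omega-\omega=dk_a$ and $A_ak_a=0$. Replace $\omega$ by $\omega+d(\phi_ak_a)$, for each tame $a$ in turn. By the uniqueness of $k_a$ each step retains the earlier invariance properties, and also the vanishing near a compact saturated set. Finally $d(\omega'(v))=\mathcal L_v\omega'=0$ on $V_a$.
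\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_obs}]
Our model for $BG$ is $(\HH^2\times\R^2)/G$, where $(m,\gamma)$ acts by $(q,a)\mapsto(\gamma q,\gamma a+m)$. The form $da$ takes values in the flat bundle $\mathcal E$ with holonomy $\Gamma$. The class $x$ is represented by $\sum_i\xi_i\wedge da_i$, where $\xi$ is a closed $\mathcal E^*$-valued $1$-form on $\HH^2/\Gamma$. Pull these objects back to $M$, and let $\rho$ be the composition $\pi_1(M)\to G\to\Gamma$. Let $\alpha$ be the form obtained from $da$ by Lemma \ref{lem_avg}.

Let $\mathcal R$ be the set of $z$ such that all indices $a$ with $z\in V_a$ are tame, $\mathcal D_z$ is a line, and $\alpha(\mathcal D_z)\neq0$. This set is saturated. It is also closed, since the $V_a$ are open and $\alpha(v)$ is parallel on them. The lines $\alpha(\mathcal D_z)$ agree locally on $\mathcal R$ with parallel line subbundles of $\mathcal E$. As $\mathcal R$ is compact they extend to a parallel line subbundle on a neighborhood of $\mathcal R$. The stabilizer of a line in $\Gamma$ is solvable and free, so $\rho$ has cyclic image on each component of this neighborhood.

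Next, $\mathcal R$ meets no wild $U_b$. Indeed at a point of $\mathcal R$ some orbit loop represents a nonzero element $m\in\Z^2\leq G$. A wild orbit loop through the same point would commute with it, at least after passing to powers. Then a nontrivial element of $\Gamma$ would fix $m$, which is impossible.

Every cyclic subgroup $C\leq\Gamma$ has $H^1(C;(\R^2)^*)=0$, because $1$ is not an eigenvalue of a nontrivial element. Using Lemma \ref{lem_wild} we conclude that $\xi$ is exact near each of the disjoint compact sets $\mathcal R$ and $K_\rho$. Subtract an exact form so that $\xi$ vanishes near both, and then apply Lemma \ref{lem_avg}. Tame orbit loops are contractible in $\HH^2/\Gamma$, so the periods of $\xi$ over them vanish. Hence the new form $\xi$ is horizontal, and it is zero on $\mathcal R\cup K_\rho$.

Let $p$ and $\omega$ be the horizontal forms of Lemmas \ref{lem_p1} and \ref{lem_hyp}, and consider the top degree form
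\[
\Omega=p\wedge\Big(\sum_i\xi_i\wedge\alpha_i\Big)\wedge\omega .
\]
It vanishes on $\mathcal R\cup K_\rho$. If $\dim\mathcal D_z\geq2$ then $\iota_v\iota_w\Omega=0$ for independent $v,w\in\mathcal D_z$, since each term has only one factor which is not horizontal and that factor is a $1$-form. At the remaining points $\mathcal D_z$ is a line which also annihilates $\alpha$. Thus $\Omega=0$ everywhere.
\end{proof}

\section{Geometry of Torus Bundles}\label{sec_tb}

In this section $\Gamma$ can be any torsion free subgroup of $SL_2(\Z)$. We view $\HH^2$ as the space of inner products $q$ on $\R^2$ of determinant one, and write $q^*$ for the dual inner product. Let $\hat G=\Z^2\rtimes\Gamma$ act on $\HH^2\times\R^2\times(\R^2/\Z^2)\times(\R/\Z)$ by
\[
(m,\gamma):(q,y,a,b)\mapsto(\gamma q,\ \gamma^{-T}y+m,\ \gamma a,\ b+m\cdot\gamma a).
\]
The quotient $N$ is a flat $T^3$-bundle over the aspherical manifold $E=(\HH^2\times\R^2)/\hat G$. The forms
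\[
u=dy_1\wedge dy_2,\qquad \theta=db-y\cdot da
\]
are invariant, as are $q(da,da)$ and $q^*(dy,dy)$.

For a smooth map $s:Y\to E$ let $N_s=s^*N$. Translation in $b$ makes $N_s$ a principal circle bundle over a flat $T^2$-bundle $Z_s\to Y$, with connection form $\theta$. Let $L_s\to Z_s$ be the associated line bundle and $D_s$ its disc bundle. These depend only on the homotopy class of $s$. Since $d\theta=-\sum dy_i\wedge da_i$, integration over the fibers of $Z_s\to Y$ sends
\begin{equation}\label{eq_c1}
c_1(L_s)^2\ \longmapsto\ \pm2\,s^*u .
\end{equation}

\begin{definition}
A \emph{torus piece} is a compact manifold which is a $T^r$-bundle, $r\geq1$, with structure group $T^r\rtimes GL_r(\Z)$. A \emph{toric decomposition} of a compact six-manifold is a decomposition along disjoint closed hypersurfaces into torus pieces and disc bundles $D_s$ over closed surfaces $Y$. We regard $\partial D_s=N_s$ as a $T^3$-bundle. On each hypersurface we require the local torus action from one side to be the restriction of that from the other side to a subtorus.
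\end{definition}

The aim of the section is the following estimate.

\begin{prop}\label{prop_cost}
If a closed six-manifold $M$ has a toric decomposition with disc bundles $D_{s_j}$, then $\MinVol(M)\leq C\sum_j\int_{Y_j}|s_j^*u|$ for a universal constant $C$.
\end{prop}

We will use repeatedly that the curvature is bounded in terms of the structure functions of a local orthonormal frame and their first derivatives. For an invariant metric $k$ on a torus piece let $k(\epsilon)$ be the result of scaling the fibers by $\epsilon$. The next lemma is a special case of the construction in \cite{CG1}.

\begin{lemma}\label{lem_pieces}
Let $P$ have a toric decomposition without disc bundles, and let $k$ be an invariant metric on $\partial P$. There are a constant $K$ and metrics $g_\epsilon$ on $P$, with $|sec|\leq K$ and $\Vol(g_\epsilon)\to0$, which near $\partial P$ are the product of $k(\epsilon)$ with an interval.
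\end{lemma}
\begin{proof}
On each hypersurface choose a metric invariant under the larger torus. Extend these metrics and $k$ to invariant metrics on the pieces which are products near the boundaries, and scale all fibers by $\epsilon$.

Consider a hypersurface with tori $T'\subseteq T$. Let $k(\epsilon,\tau)$ be its metric with the $T'$-orbits scaled by $\epsilon$ and their orthogonal complements in the $T$-orbits scaled by $\tau$. The two sides induce $k(\epsilon,1)$ and $k(\epsilon,\epsilon)$. Insert a cylinder $dt^2+k(\epsilon,\tau(t))$ of length $O(\log\epsilon^{-1})$, on which $\tau$ goes from $1$ to $\epsilon$ and $\log\tau$ has bounded derivatives. The total volume is $O(\epsilon\log\epsilon^{-1})$.

For the curvature, use invariant orthonormal frames adapted to $T'\subseteq T$. Their vertical members commute, bracketing with a horizontal member preserves both vertical distributions, and the structure functions are constant on orbits. Since $\epsilon\leq\tau\leq1$, the scaling multiplies each structure function by a factor at most one. The only new ones are the logarithmic derivatives of $\tau$.
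\end{proof}

\begin{lemma}\label{lem_core}
Let $Y$ be compact of dimension at most two, let $s:Y\to E$, and let $h\geq s^*q^*(dy,dy)$ be a metric on $Y$. For all large $R$ the metric
\[
k_R=R^2h+R^{-2}q(da,da)+\theta^2
\]
on $N_s$ has local orthonormal frames whose structure functions, and their first derivatives, are bounded by a universal constant. The same holds for $k_R(\epsilon)$ for all $\epsilon>0$. The volume of $k_R$ is $R^{\dim Y-2}\Vol(h)$.
\end{lemma}
\begin{proof}
Locally write $q(a,a)=|Qa|^2$ with $Q$ a smooth matrix function on $Y$. Use an $h$-orthonormal coframe multiplied by $R$, the two components of $e=R^{-1}Q\,da$, and $\theta$. Then
\[
de=dQ\,Q^{-1}\wedge e,\qquad d\theta=-\sum_i(RQ^{-T}dy)_i\wedge e_i .
\]
All coefficients are functions on $Y$. Those in $d\theta$ are at most one by the assumption on $h$. The others, and all first derivatives, are $O(R^{-1})$. Multiplying $e$ and $\theta$ by $\epsilon$ does not change these equations.
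\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_cost}]
We describe the construction at one disc bundle $D_s$. Fix a metric $h_0$ on $Y$ and let $h=s^*q^*(dy,dy)+\eta h_0$. As $\eta\to0$ we have $\Area(h)\to\int_Y|s^*u|$. Fix $\eta$, and then fix $R$ as in Lemma \ref{lem_core}. On $D_s$ replace $\theta^2$ in $k_R$ by $dr^2+f(r)^2\theta^2$, where $f$ is a fixed function equal to $2\pi r$ near the center and to $1$ near the boundary. This metric has universally bounded curvature and volume at most $C\Area(h)$.

After inserting collars we may assume the complement $P$ of the disc bundles carries the full $T^3$-action along its boundary. Give it the metric $g_\epsilon$ of Lemma \ref{lem_pieces} with $k=k_R$. We may assume $K\geq1$. Join $D_s$ to $P$ by a cylinder $dt^2+k_R(\tau(t))$, where $\tau$ goes from $1$ to $\epsilon$, $\tau\leq Ce^{-t}$, and $\log\tau$ has universally bounded derivatives. By Lemma \ref{lem_core} the cylinder has universally bounded curvature.

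The constant $K$ is not universal, but it is independent of $\epsilon$, while the cylinder becomes long as $\epsilon\to0$. Multiply the metric by $e^{2\psi}$, where $\psi=0$ on the disc bundles, $e^{2\psi}=K$ on $P$, and on each cylinder $0\leq\psi(t)\leq t/4$ with $|\psi'|,|\psi''|\leq1$. The curvature is now universally bounded everywhere. The cylinder has volume at most $C\Area(h)\int_0^\infty e^{3t/2-3t}dt$, and $P$ has volume $K^3\Vol(g_\epsilon)$. Let $\epsilon\to0$ and then $\eta\to0$.
\end{proof}

\section{Geometry of Torus Bundles II}\label{sec_tb2}

We now return to the group $\Gamma$ of the introduction, and show that only the signed area $\int s^*u$ matters.

\begin{prop}\label{prop_cancel}
Let $Y$ be a closed connected oriented surface and let $s:Y\to E$ be surjective on fundamental groups with $\int_Ys^*u=0$. For every $\delta>0$ the manifold $D_s$ has a toric decomposition with a single disc bundle $D_{s'}$, such that $\int|s'^*u|<\delta$. The decomposition induces the original $T^3$-action on $\partial D_s$.
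\end{prop}

Suppose $s$ is extended over a $1$-handle $D^2\times[0,1]$ attached orientably to two disjoint discs in $Y$. Let $Y'$ be the surface obtained by the corresponding surgery, and let $s':Y'\to E$ be a smooth map homotopic to the restriction of the extension. We say that $s'$ is obtained from $s$ by \emph{adding a handle}. If $s$ is surjective on fundamental groups then so is $s'$. The point of the next lemma is that handles can be added without changing the ambient manifold.

\begin{lemma}\label{lem_handle}
Let $s$ be surjective on fundamental groups and let $s'$ be obtained by adding a handle. Then $D_s$ has a toric decomposition into $D_{s'}$ and two torus pieces, inducing the original action on $\partial D_s$.
\end{lemma}
\begin{proof}
The orbit space of the local $T^3$-action on $D_s$ is $Y\times[0,1]$, where $Y\times\{0\}$ corresponds to the zero section $Z_s$. By surjectivity the core of the handle is homotopic in $E$, relative to its endpoints, to the image of a path in $Y$. Lift this path to an embedded arc in $Y\times[0,1)$ which meets $Y\times\{0\}$ only at its endpoints. Let $J\cong D^2\times[0,1]$ be a tubular neighborhood of the arc, with ends in $Y\times\{0\}$.

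The flat $T^3$-bundle is trivial over $J$, and the circle in the variable $b$ is collapsed over the two ends of $J$. So the preimage of $J$ in $D_s$ is $T^2\times D^2\times S^2$. Here $T^2$ is the torus in the variable $a$, the circle rotates $S^2$, and $Z_s$ meets this set in $T^2\times D^2\times\{\text{poles}\}$. Let $\ell\subseteq S^2$ be the meridian $b=0$ and let $D'\subseteq D^2$ be a smaller disc. Consider the annulus
\[
A=\big((D^2\setminus D')\times\{\text{poles}\}\big)\cup\big(\partial D'\times\ell\big)\subseteq D^2\times S^2
\]
with its corners smoothed. The normal field of $A$ which points into $(D^2\setminus D')\times\ell$ trivializes its oriented normal bundle. Near $\partial A$ this agrees with the trivialization $b=0$.

Replace the part of $Z_s$ over $J$ by $T^2\times A$. We obtain a submanifold $Z'$ which is a $T^2$-bundle over $Y'$. A thin tubular neighborhood of $Z'$ carries a local $T^3$-action: we use the old action away from $J$, and on $T^2\times A\times D^2$ we use translations of $T^2$ and rotations of the normal disc. Its boundary is the flat $T^3$-bundle pulled back by $Y'\to(Y\times\{0\})\cup J\to Y$. By the choice of the arc it has the same monodromy as $N_{s'}$. So the neighborhood is $D_{s'}$.

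Take a collar of $\partial D_{s'}$ in the complement of $D_{s'}$, and add the part of the complement which does not lie over $J$. The $T^3$-actions agree where these sets meet, so after rounding corners their union is a torus piece with fiber $T^3$. What remains is the product of $T^2$ with the complement of a neighborhood of $A$ in $D^2\times S^2$. This is a torus piece with fiber $T^2$, and on its boundary $T^2$ acts as a subtorus of $T^3$.
\end{proof}

The handles will be chosen by a classical exhaustion argument from ergodic theory.

\begin{proof}[Proof of Proposition \ref{prop_cancel}]
Give $Y$ the measure $|s^*u|$. The open sets $Y_\pm$ on which $\pm s^*u>0$ have equal measure. On a small disc in $Y_\pm$ we can lift $s$ to a map $(q,y)$ into $\HH^2\times\R^2$, and then $y$ modulo $\Z^2$ is a measure preserving embedding into $\R^2/\Z^2$. In each of $Y_\pm$ fix at most $m$ disjoint open discs of this kind, with lifts, which cover all but measure $\delta/8$. We call them charts.

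Let $\mathcal A$ be the automorphism of $\R^2/\Z^2$ by which some nontrivial element of $\Gamma$ acts on $y$. It is hyperbolic and hence mixing. Call two closed discs $D^+$ and $D^-$, lying in charts of $Y_+$ and $Y_-$, \emph{matched} if $y(D^-)=\mathcal A^ky(D^+)$ for some $k$. We claim that there are finitely many disjoint matched pairs whose complement in each of $Y_\pm$ has measure less than $\delta/4$.

Suppose finitely many pairs have been chosen. The remaining parts of $Y_+$ and $Y_-$ have equal measure, and we assume it is at least $\delta/4$. Then some chart in each of $Y_\pm$ contains an unused open set $O_\pm$ of measure at least $\delta/8m$. By mixing, for large $k$ the open set $\mathcal A^ky(O_+)\cap y(O_-)$ has measure at least $\frac12(\delta/8m)^2$. Fill half of it with finitely many disjoint closed discs, and so obtain new matched pairs. Each round uses up a definite amount of measure, and the claim follows.

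Consider a matched pair. After changing the lift on $D^-$ by an element of $\hat G$, there is a diffeomorphism $\varphi:D^+\to D^-$ with $y\circ\varphi=y$. It reverses orientation, since $s^*u$ has opposite signs on the two discs. Attach a handle $D^+\times[0,1]$ by the identity and $\varphi$. Extend $s$ over it by
\[
(z,t)\mapsto(q_t(z),y(z)),
\]
where $q_t(z)$ is the geodesic in $\HH^2$ from $q(z)$ to $q(\varphi(z))$. On the tube $\partial D^+\times[0,1]$ the map $y$ has rank at most one, so $u$ pulls back to zero. We smooth the resulting map by reparametrizing collars of the seams, which does not change the integral of $|u|$.

Adding these handles removes all the matched discs, and so produces a map $s'$ with $\int|s'^*u|<\delta$. Now apply Lemma \ref{lem_handle} once for each handle.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

\begin{proof}[Proof of Theorem \ref{thm_main}]
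We begin with $n=6$. Fix a nonzero $x\in H^1(\Gamma;(\R^2)^*)$, represented by $\sum\xi_i\wedge da_i$ as in Section \ref{sec_pol}. On $E$ we have the closed form
\[
v=\xi_1\wedge dy_2-\xi_2\wedge dy_1 .
\]
The manifold $E$ is homotopy equivalent to a $T^2$-bundle over a graph, so $H^1(\Gamma;H^1(T^2;\R))$ injects into $H^2(E;\R)$. The class of $v$ is a nonzero element of this subspace. The class of $u$ is integral and is nonzero on the fiber. Hence there is an integral homology class on which $u$ vanishes and $v$ does not. Represent it by a map $s:Y\to E$ from a closed connected oriented surface. After adding handles we may assume $s$ is surjective on fundamental groups.

The coordinates $(q,a)$ define a map $f_s:Z_s\to BG$. Write $c=c_1(L_s)$. Integrating over the fibers gives
\[
\langle c^2,[Z_s]\rangle=\pm2\int_Ys^*u=0,\qquad
\langle f_s^*x\cup c,[Z_s]\rangle=\pm\int_Ys^*v\neq0 .
\]
Also $\sigma(Z_s)=0$, because $TZ_s$ is the sum of a flat bundle and the pullback of $TY$.

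We use the manifolds $F^\circ\subseteq F$ and the sign $e$ of Example \ref{ex_F}. Let $L_0\to T^2$ have degree $e$. Choose a closed connected oriented surface $\Sigma_0$ and a map $\beta:\Sigma_0\to BG$ with
\[
e\,\beta_*[\Sigma_0]=(f_s)_*(c\cap[Z_s])\in H_2(BG;\Z).
\]
Then $\langle x,\beta_*[\Sigma_0]\rangle\neq0$. For any complex $X$ the oriented bordism group $\Omega_4(X)$ is $H_4(X;\Z)\oplus\Z$, the second factor being the signature. Since $BG$ is homotopy equivalent to a $3$-complex,
\[
\Omega_4(BG\times\CP^\infty)=H_2(BG;\Z)\oplus\Z\oplus\Z .
\]
The three components are the image of the dual of $c_1$, the number $c_1^2$, and the signature. They agree for $(Z_s,L_s,f_s)$ and $(T^2\times\Sigma_0,L_0,\beta)$. So these are joined by a connected oriented bordism $W^5$ with a line bundle and a map to $BG$. Let $S(W)$ and $D(W)$ be the circle bundle and the disc bundle. Define
\[
M=(F^\circ\times\Sigma_0)\ \cup\ \bigsqcup_{12}\big(S(W)\cup D_s\big),
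\]
where one copy of $S(W)\cup D_s$ is glued to each boundary component of $F^\circ\times\Sigma_0$. The maps on the pieces fit together to give $f:M\to BG$.

The manifolds $F^\circ\times\Sigma_0$ and $S(W)$ are torus pieces with fibers $T^2$ and $S^1$. The circle of $S(W)$ is the vanishing cycle at one end and the circle in the variable $b$ at the other. So we have a toric decomposition of $M$. Refine it inside each $D_s$ by Proposition \ref{prop_cancel} and apply Proposition \ref{prop_cost}. This gives $\MinVol(M)\leq12C\delta$ for every $\delta>0$, and hence $\MinVol(M)=0$.

Attaching twelve copies of $D(W)$ to $F\times\Sigma_0\times[0,1]$ gives a bordism over $BG$ from $F\times\Sigma_0$ to $M$. Therefore
\[
\langle p_1(M)\cup f^*x,[M]\rangle=3\sigma(F)\,\langle x,\beta_*[\Sigma_0]\rangle\neq0 .
\]

For $n\geq8$ take the product of $M$ with a closed connected oriented hyperbolic manifold $H$ of dimension $n-6$. The minimal volume is still zero, and the number in Theorem \ref{thm_obs} is still nonzero. In a finite cover this number is multiplied by the degree. It is also three times a higher signature for the linear group $G\times\pi_1(H)$, so by \cite{GHW} it is an oriented homotopy invariant. Theorem \ref{thm_obs} now completes the proof.
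\end{proof}

\section{Proof of Theorem \ref{thm_dense}}\label{sec_dense}

Let $\mathcal P=p_1^2-2p_2$, the sum of the fourth powers of the Chern roots. For a closed oriented manifold of dimension $n\geq10$ let $\nu(M)$ be the simplicial norm of $\mathcal P(M)\cap[M]\in H_{n-8}(M;\R)$.

Gromov proved that if $Ric\geq-(n-1)$ then the simplicial norm of a homology class is at most $C(n)$ times its mass \cite[\S2.5]{G}. Applied to the Chern--Weil form of $\mathcal P$ this gives his bound
\begin{equation}\label{eq_nu}
\nu(M)\leq C(n)\MinVol(M).
\end{equation}
In degrees at least two the simplicial norm is additive on wedges \cite[\S3.5]{G}, \cite{BBF}. The pinching map onto $M_1\vee M_2$ therefore shows that for any closed oriented $S$
\begin{equation}\label{eq_add}
\nu(M_1\#M_2\#S)\geq\nu(M_1)+\nu(M_2).
\end{equation}
The other ingredient is the following.

\begin{prop}\label{prop_small}
For $n\geq10$ there are closed connected oriented $n$-manifolds $M_Q$ with $\nu(M_Q)>0$, such that $\MinVol(M_Q)\to0$ and $b_1(M_Q)\to\infty$ as $Q\to\infty$.
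\end{prop}

We use the notation of Section \ref{sec_tb}, with $\Gamma$ now the cyclic group whose generator acts on $y$ by $(y_1,y_2)\mapsto(y_1+y_2,y_2)$. Over an invariant horocycle with parameter $t$ the manifold $E$ has coordinates $(t,y_1,y_2)$, with $y$ taken modulo $\Z^2$ and $(t,y_1,y_2)\sim(t+1,y_1+y_2,y_2)$.

Let $c_j=r_j/q_j$ be the Farey fractions of order $Q\geq3$ in increasing order. They are periodic modulo $1$, and we take $j$ modulo the period $J$. Recall that $c_{j+1}-c_j=1/q_jq_{j+1}\leq1/Q$, and that there are integers $k_j\geq1$ with
\begin{equation}\label{eq_farey}
(r_{j-1},q_{j-1})+(r_{j+1},q_{j+1})=k_j(r_j,q_j).
\end{equation}
Let $\gamma_j(\tau)=(q_j\tau,0,c_j)$ for $\tau\in\R/\Z$. This is a closed curve in $E$ along which $dy=0$.

\begin{lemma}\label{lem_farey}
There are compact connected oriented surfaces $S_j$ and maps $s_j:S_j\to E$ whose boundary circles are $\gamma_{j-1}$, $\gamma_{j+1}$, and $k_j$ copies of $-\gamma_j$. The numbers $a_j=\int s_j^*u$ are equal to $\int|s_j^*u|$, and they satisfy $\sum_jq_ja_j=1$ and $\sum_ja_j\to0$ as $Q\to\infty$.
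\end{lemma}
\begin{proof}
For each $i$ the map $(\tau,c)\mapsto(q_i\tau,(q_ic-r_i)\tau,c)$ is a cylinder in $E$. It passes through $\gamma_i$ at $c=c_i$ and pulls $u$ back to $(q_ic-r_i)\,d\tau\wedge dc$. Take this cylinder for $i=j-1$ over $[c_{j-1},c_j]$, and for $i=j+1$ over $[c_j,c_{j+1}]$ with the opposite orientation. By \eqref{eq_farey} the sum of their ends in the torus $\{y_2=c_j\}$ is homologous there to $k_j\gamma_j$. Complete $S_j$ by a connected surface in this torus, on which $u$ vanishes. The pullback of $u$ is nonnegative, and
\[
a_j=\frac1{2q_{j-1}q_j^2}+\frac1{2q_{j+1}q_j^2}=\frac{w_j}{q_j},\qquad w_j=\frac{c_{j+1}-c_{j-1}}2 .
\]
We have $\sum w_j=1$ and $w_j\leq1/Q$. At most $m^2$ indices have $q_j\leq m$, so $\sum a_j\leq 1/m+m^2/Q$ for every $m$.
\end{proof}

After reparametrizing collars we may assume $s_j$ is smooth and is independent of the collar coordinate near $\partial S_j$.

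\begin{proof}[Proof of Proposition \ref{prop_small}]
Let $d=n-8\geq2$. By \cite{Mi} and \cite{L} there is a closed oriented hyperbolic $(d+1)$-manifold with two disjoint connected two-sided totally geodesic hypersurfaces whose union does not separate. Cut along the first to obtain a manifold $W$. Its boundary $\Sigma$ has two components, which are exchanged by an orientation reversing isometry. Let $W_j$ be the $(k_j+2)$-fold cyclic cover of $W$ dual to the second hypersurface. It is connected, and its boundary consists of $k_j+2$ copies of $\Sigma$.

There are also $k_j+2$ boundary circles among the $S_i$ which map to $\gamma_j$. We can therefore form a closed connected oriented $(d+2)$-manifold
\[
Y=\bigsqcup_j(S_j\times\Sigma)\ \cup\ \bigsqcup_j(S^1\times W_j),
\]
gluing by the identity of $S^1$ and by isometries of $\Sigma$ chosen to match the orientations. The maps $s_j$ and $\gamma_j$ define $s:Y\to E$. Let $M_Q\to Z_s$ be the $\CP^2$-bundle $\mathbb P(L_s\oplus\mathbb C^2)$, which has dimension $d+8=n$.

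The pieces of $Y$ form a connected graph with $3J$ vertices and at least $6J$ edges. Hence $b_1(M_Q)\geq b_1(Y)\geq3J\to\infty$.

We next bound the minimal volume. Fix a metric on $W$ which is a product near the boundary and induces the hyperbolic metric $g_\Sigma$ there, and lift it to metrics $g_j$ on $W_j$. Choose metrics $h_0$ on the $S_j$ which are products near the boundary and induce $d\tau^2$ on it. Set $h_j=s_j^*q^*(dy,dy)+\eta h_0$. Give $Y$ the metric which is $R^2h_j+g_\Sigma$ on $S_j\times\Sigma$ and $R^2\eta\,d\tau^2+g_j$ on $S^1\times W_j$, and add $R^{-2}q(da,da)+\theta^2$ to obtain a metric on $N_s$. By Lemma \ref{lem_core}, for large $R$ its curvature is bounded by a constant depending only on $W$. Its volume is
\[
\Vol(\Sigma)\sum_j\Area(h_j)+O(R^{-1}).
\]
Now $M_Q=(N_s\times\CP^2)/S^1$. The Killing field of this circle action has length at least one and bounded derivative. So the quotient metric has bounded curvature by O'Neill's formula, and volume at most $C\Vol(N_s)$. Let $R\to\infty$ and then $\eta\to0$. We find $\MinVol(M_Q)\leq C(n)\sum a_j\to0$.

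It remains to show $\nu(M_Q)>0$. Collapse each $S_j\times\Sigma$ to a copy $\Sigma_j$ of $\Sigma$ and each $S^1\times W_j$ to $W_j$. This gives a map $\pi:Y\to X$, where $X$ consists of the hyperbolic manifolds $W_j$ glued by isometries along their totally geodesic boundaries. By Reshetnyak's gluing theorem $X$ is locally CAT$(-1)$, so it is aspherical with hyperbolic fundamental group. By Mineyev \cite{Min} every class in $H^d(X;\R)$ is represented by a bounded cocycle.

Since the $W_j$ are connected, the kernel of $H_d(\bigsqcup\Sigma_j)\to H_d(X)$ is spanned by the classes
\[
\partial[W_j]=[\Sigma_{j-1}]+[\Sigma_{j+1}]-k_j[\Sigma_j].
\]
By \eqref{eq_farey} there is thus a class $\zeta\in H^d(X;\R)$ with $\langle\zeta,[\Sigma_j]\rangle=q_j$ for all $j$. The form $s^*u$ is supported in the interiors of the $S_j\times\Sigma$, so
\[
\langle s^*u\cup\pi^*\zeta,[Y]\rangle=\sum_ja_jq_j=1 .
\]
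The class $\mathcal P$ is additive. It vanishes on the flat vertical bundle of $Z_s$, and $\mathcal P(TY)$ contributes nothing to integrals over the fibers. The tangent bundle along the $\CP^2$-fibers has stable Chern roots $z+c,z,z$, where $c=c_1(L_s)$ and $z^2(z+c)=0$. Integration over these fibers sends $z^2,z^3,z^4$ to $1,-c,c^2$, and so sends $(z+c)^4+2z^4$ to $5c^2$. With \eqref{eq_c1} we obtain
\[
\langle\mathcal P(M_Q)\cup\pi^*\zeta,[M_Q]\rangle=\pm10 .
\]
As $\zeta$ is bounded, $\nu(M_Q)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dense}]
Let $0<a<b$ and $\delta<\min\{a,(b-a)/4\}$. Let $D=D(n,a+\delta,\delta)$ be as in Theorem \ref{thm_sum}. By Gromov's bound on the first Betti number \cite{G2} there is a $\beta$ such that $b_1>\beta$ and $|sec|\leq1$ force the diameter to be at least $D$. Choose $M_1=M_Q$ with $\MinVol(M_1)<\delta$ and $b_1(M_1)>\beta$.

Suppose $M_j$ has been defined, with $b_1(M_j)>\beta$ and $\MinVol(M_j)\leq a$. Theorem \ref{thm_sum} gives $M_{j+1}=M_j\#M_1\#S$ with $\MinVol(M_{j+1})\leq a+3\delta<b$, and again $b_1(M_{j+1})>\beta$. By \eqref{eq_add} we have $\nu(M_j)\geq j\,\nu(M_1)$, so by \eqref{eq_nu} the process cannot continue forever. The last manifold has minimal volume in $(a,b)$.
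\end{proof}

\appendix
\section{Connected Sums}\label{sec_sum}

Here we prove Theorem \ref{thm_sum}. A sequence of metrics is called \emph{regular} if each covariant derivative of the curvature is bounded along the sequence. We use the following results.

\begin{enumerate}
\item[(a)] (\cite{Sh}, \cite{R2}) For each $\delta'>0$, any sequence of metrics with $|sec|\leq1$ on closed $n$-manifolds is $(1+\delta')$-bi-Lipschitz to a regular sequence with $|sec|\leq1$.

\item[(b)] (\cite{F}, \cite[\S2]{CFG}) Let $(M_i,g_i,p_i)$ be regular, with $\Vol B_1(p_i)\to0$ and diameter at least one. After passing to a subsequence there are $1\leq m<n$, $r>0$, open sets $U_i\subseteq B_2(p_i)$ and proper surjections $f_i:U_i\to B^m(r)\subseteq\R^m$ with the following properties. All derivatives of $f_i$ are uniformly bounded, $|df_i(v)|\geq|v|/C$ for $v$ orthogonal to the fibers, and the fibers are connected with intrinsic diameter tending to zero.

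\item[(c)] (\cite[\S\S3--4]{CFG}) If $(F_i,h_i)$ is a regular sequence of closed manifolds with diameter tending to zero, then for large $i$ the manifold $F_i$ is an infranilmanifold, and there are metrics $\bar h_i$ induced by left invariant metrics with $\bar h_i-h_i\to0$ in $C^\infty$.

\item[(d)] (\cite{HS}) The holonomy representation of a closed flat manifold of dimension at least two is reducible over $\mathbb Q$.
\end{enumerate}

The use of (d) to deform a flat metric is taken from \cite{BDP}. By a \emph{small modification} of $(M_i,g_i,p_i)$ we mean a change of metric inside $B_2(p_i)$, after which this region has uniformly bounded curvature and volume tending to zero. The region is allowed to become very long.

\begin{lemma}\label{lem_port}
Let $n\geq4$ and let $(M_i,g_i,p_i)$ be as in (b). After passing to a subsequence there are $\ell_i^0>0$ with the following property. For any $0<\ell_i\leq\ell_i^0$ there is a small modification containing a flat product $B^{n-1}(1)\times S^1(\ell_i)$ whose core circle, of length $\ell_i$, is contractible in $M_i$.
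\end{lemma}
\begin{proof}
Let $F_i=f_i^{-1}(0)$, with induced metric $h_i$. Horizontal lifts of radial segments identify $U_i$ with $F_i\times B^m(r)$. Over a smaller ball $g_i$ and $h_i+|dx|^2$ are uniformly equivalent, and their difference has bounded derivatives, as one sees on local covers with bounded geometry. Interpolate between them with a cutoff function and decrease $r$. After this small modification $U_i$ is the Riemannian product $F_i\times B^m(r)$. The sequence $h_i$ is regular and $\Vol(h_i)\to0$.

We first reduce to the case $m\geq2$. Suppose $m=1$. By (c), and another interpolation, we may assume $h_i$ is induced by a left invariant metric on a nilpotent Lie algebra $\mathfrak n$ of dimension $n-1$. Its structure constants are bounded, since the scalar curvature is a negative multiple of the sum of their squares. Choose a rational, central, holonomy invariant subspace $0\neq\mathfrak z\neq\mathfrak n$. If $\mathfrak n$ is not abelian take the last nonzero term of the lower central series, and otherwise use (d). For $t\geq0$ set
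\[
h_i^t=e^{2t}h_i|_{\mathfrak z^\perp}+e^{-2nt}h_i|_{\mathfrak z}.
\]
These are metrics on $F_i$. Their structure constants do not increase with $t$, and $\Vol(h^t_i)\leq e^{-2t}\Vol(h_i)$. Their diameter tends to infinity with $t$, because a finite cover of $F_i$ fibers over a nilmanifold with Lie algebra $\mathfrak n/\mathfrak z$. Choose $t_i$ so that the diameter is one.

Insert a cylinder $d\sigma^2+h_i^{t(\sigma)}$ on which $t$ rises from $0$ to $t_i$, stays there on an interval of length two, and returns to $0$. We take $t$ to have bounded derivatives and unit speed away from the turning points. This is a small modification. Now apply (b) to $(F_i,h_i^{t_i})$ and take the product of the resulting map with the coordinate $\sigma$. We obtain maps as in (b) with $m\geq2$, and the first paragraph applies to them.

So let $m\geq2$. Replace the metric on $B^m(r)$ by a fixed metric, Euclidean near the boundary, which contains a product $S^1\times S^{m-2}\times[-1,1]$. When $m=2$ we read $S^{m-2}$ as a point. Then $M_i$ contains a product $S^1\times G_i\times[-1,1]$, where $G_i=F_i\times S^{m-2}$ has bounded curvature and volume tending to zero. The circle factor is contractible in $M_i$.

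We insert a cylinder here in three stages, followed by their mirror images. First shrink the circle exponentially to length $\ell_i$. This has bounded curvature and volume at most $C\Vol(G_i)$. Second, choose any path of metrics on $G_i$, constant near its ends, which leads to a metric containing a flat ball. Expand $G_i$ exponentially by a large factor $\Lambda_i$, and then follow the path with all lengths, including the length of the path, multiplied by $\Lambda_i$. For $\Lambda_i$ large the curvature is bounded independently of $i$, and the flat ball has radius at least one. Third, keep the metric constant on an interval of length two.

The last two stages have volume $\ell_iV_i$, where $V_i$ does not depend on $\ell_i$. Choose $\ell_i^0\to0$ with $\ell^0_iV_i\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sum}]
Consider two sequences of manifolds as in the statement whose diameters tend to infinity. It is enough to prove the estimate for large $i$ along a subsequence. Fix $\delta'>0$ and use (a) to make both sequences regular. The volumes are bounded, so in each sequence there are points $p_i$ with $\Vol B_1(p_i)\to0$.

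Apply Lemma \ref{lem_port} to both sequences with the same $\ell_i$. Remove $B^{n-1}(1/2)\times S^1(\ell_i)$ from each manifold and join the two, compatibly with the orientations, by the product of a fixed neck with $S^1(\ell_i)$. Since $n\geq4$, a contractible embedded circle is isotopic to a standard circle in a ball. Hence the resulting manifold is $M_1\#M_2\#S$, where $S$ is a union of two copies of $D^2\times S^{n-2}$ and is an $S^{n-2}$-bundle over $S^2$. On the modified region we have $|sec|\leq K$ for some $K\geq1$ independent of $i$, and the volume of this region tends to zero.

Finally we remove the constant $K$. By regularity the distance from $p_i$ can be mollified to a function with bounded gradient and Hessian. Composing it with a slowly decreasing function, we find $L$ independent of $i$ and functions $\psi_i\geq0$ with the following properties: $e^{2\psi_i}=K$ near the modified region, $e^{2\psi_i}\leq K$ everywhere, $\psi_i=0$ outside the two original balls $B_L(p_i)$, and $|\nabla\psi_i|,|\nabla^2\psi_i|\leq\delta'$.

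After multiplying the metric by $e^{2\psi_i}$ we have $|sec|\leq1+C(n)\delta'$ everywhere. The added volume tends to zero, because $\Vol B_L(p_i)\to0$ by volume comparison. After rescaling to $|sec|\leq1$ the total volume is at most
\[
(1+C(n)\delta')\big(\Vol(g_1)+\Vol(g_2)\big)+o(1).
\]
Choosing $\delta'$ small in terms of $n$, $V$ and $\delta$ finishes the proof.
\end{proof}

\end{document}
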